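\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb N}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\eps{\varepsilon}
\newcommand\bu{{\mathbf u}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Large prime divisors of shifted factorials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-zero polynomial with integer coefficients. We prove that the largest prime divisor of $n!+f(n)$ exceeds $\lambda n\log n$ for a set of $n$ of lower density at least $1-2\lambda$. Hence its ratio to $n$ is unbounded, and even tends to infinity along a set of density one. The best earlier result was that the upper limit of this ratio is at least $1+9\log 2$. Our bound comes from an estimate for the multiplicative rank of these numbers, which also covers shifts such as $2^n-1$, and which we refine for constant shifts. As a complement, we lower the bound for the number of $n\le N$ such that $n!$ is a value of a given non-linear polynomial from $O(N^{33/34})$ to $O((\log N)^3)$.
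\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $P(m)$ be the largest prime divisor of an integer $m>1$. Euclid's argument gives $P(n!+1)>n$, and it has proved hard to do much better, even for infinitely many $n$. The present record is the following theorem of Lai~\cite{Lai}.

\begin{theorem}\label{thm:Lai}
For every non-zero polynomial $f\in\Z[X]$, we have
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac{P(n!+f(n))}{n}\ge 1+9\log 2=7.238\ldots .
\end{equation}
\end{theorem}

The problem goes back to Erd\H os and Stewart~\cite{ES}, who showed in 1976 that for $f=1$ this upper limit is larger than $2$. They also proved that $P(n!+1)>n+\eps(n)n^{1/2}$ for almost all $n$, whenever $\eps(n)\to0$. Luca and Shparlinski~\cite{LS1} obtained the constant $5/2$ for all $f$, and Stewart~\cite{St} obtained $11/2$ for $f=1$. For the shift $f(n)=2^n-1$, the constant $1.263\ldots$ of~\cite{LS2} has been raised to about $1.32$ in~\cite{Lai}.

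These works leave open whether the upper limit in~\eqref{eq:limsup} is infinite. A positive answer is expected: Murty and Wong~\cite{MW} have deduced from the $abc$ conjecture that
\begin{equation}\label{eq:MW}
P(n!+1)>(1+o(1))\,n\log n .
\end{equation}

\subsection{Main results}
We answer this question unconditionally for every $f$, and reach the order of magnitude of~\eqref{eq:MW} for a positive proportion of $n$.

Call a function $f:\N\to\Z$ an \emph{admissible shift} if $f(n)\ne0$ for all large $n$ and
\begin{equation}\label{eq:adm}
\limsup_{n\to\infty}\frac{\log|f(n+1)/f(n)|}{\log n}\le 0 .
\end{equation}
All non-zero polynomials are admissible, and so is $2^n-1$. Condition~\eqref{eq:adm} implies $\log|f(n)|=o(n\log n)$, so we can fix $n_0\ge2$ such that
\begin{equation}\label{eq:n0}
0<|f(n)|<n!/2,\qquad n\ge n_0 .
\end{equation}
For a finite set $\cA$ of integers $n\ge n_0$, let $\rk_f(\cA)$ be the rank of the subgroup of $\Q^*$ generated by the numbers $n!+f(n)$, $n\in\cA$. Thus $\rk_f(\cA)$ is the largest number of multiplicatively independent ones among them.

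\begin{theorem}\label{thm:rank}
Let $f$ be an admissible shift, and let $\eps>0$. If $N$ is large enough in terms of $f$ and $\eps$, then every set $\cA$ of integers in $[n_0,N]$ satisfies
$$
\rk_f(\cA)\ge\left(\frac12-\eps\right)|\cA|-\frac{2N}{\log N}.
$$
\end{theorem}

In the next three corollaries $f$ is any admissible shift, and $\omega(m)$ counts the distinct primes dividing $m$.

\begin{corollary}\label{cor:omega}
As $N\to\infty$, we have
$$
\omega\left(\prod_{n=n_0}^N\bigl(n!+f(n)\bigr)\right)\ge\left(\frac12+o(1)\right)N .
$$
\end{corollary}

\begin{corollary}\label{cor:density}
For $0<\lambda<1/2$, the set of $n\ge n_0$ with
\begin{equation}\label{eq:lambda}
P(n!+f(n))>\lambda n\log n
\end{equation}
has lower density at least $1-2\lambda$. In particular,
$$
\limsup_{n\to\infty}\frac{P(n!+f(n))}{n\log n}\ge\frac12 .
$$
\end{corollary}

\begin{corollary}\label{cor:almost}
If $\psi(n)\to\infty$, then
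$$
P(n!+f(n))>\frac{n\log n}{\psi(n)}
$$
for all $n$ outside a set of density zero. Moreover, for each fixed $C>0$, only $O(N/\log N)$ integers $n\in[n_0,N]$ satisfy $P(n!+f(n))\le Cn$.
\end{corollary}

When the shift is constant, as in the original problem, a $p$-adic argument improves these estimates.

\begin{theorem}\label{thm:const}
Let $f=a$ be a non-zero integer constant, and let $\eps>0$. If $N$ is large enough in terms of $a$ and $\eps$, then every set $\cA$ of integers in $[n_0,N]$ satisfies
$$
\rk_f(\cA)\ge\left(\frac23-\eps\right)|\cA|-\frac{3N}{\log N}.
$$
Consequently, for $0<\lambda<2/3$, the inequality~\eqref{eq:lambda} holds on a set of lower density at least $1-3\lambda/2$.
\end{theorem}

One may also ask how often a shifted factorial is a square, or a value of some other polynomial. For $g\in\Z[X]$ of degree at least $2$, Berend and Osgood~\cite{BO} showed that $g(x)=n!$ is solvable for only $o(N)$ integers $n\le N$. Bui, Pratt and Zaharescu~\cite{BPZ} improved this to $O(N^{33/34})$, and finiteness follows from the $abc$ conjecture~\cite{Lu}. A separate short argument gives a polylogarithmic bound.

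\begin{theorem}\label{thm:poly}
Let $g\in\Z[X]$ have degree $d\ge2$, and let $s$ be a non-zero integer. Then the number of $n\le N$ for which
\begin{equation}\label{eq:poly}
g(x)=s\cdot n!
\end{equation}
has a solution $x\in\Z$ is $O((\log N)^3)$.
\end{theorem}

The very recent preprint~\cite{BR} announces a complete solution of~\eqref{eq:poly} for $g=X^2-1$ and $s=1$, by means of a height inequality for consecutive integers. We have not checked that work and do not use it. If its inequality applies to the pairs $n!$, $n!\pm1$, then the argument of~\cite{MW} would give bounds valid for every large $n$ in the cases $f=\pm1$. We know of no such result for general shifts, and of no earlier estimate for the rank.

\subsection{Approach}
The proofs in~\cite{Lai,LS1,St} follow Chebyshev: they multiply the numbers $n!+f(n)$, $n\le N$, and bound the contribution of each prime. The logarithm of the product has order $N^2\log N$, while the bound for one prime has order $N(\log N)^2$. This produces about $N/\log N$ primes, and so can only give a constant in~\eqref{eq:limsup}.

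We avoid estimating individual multiplicities by considering many products at once. There are two steps.

The first step, in Section~\ref{sec:box}, shows that numbers of small multiplicative rank satisfy a relation with small exponents. This is an application of the box principle, and results of this kind are classical; see Loxton and van der Poorten~\cite{LvdP}. What matters here is that the exponents are smaller than $N$ as soon as the rank is below about half the number of terms.

The second step, in Section~\ref{sec:lead}, excludes such a relation among the numbers $1+f(n)/n!$. Their logarithms decrease by a factor of about $n$ at each step, so the first term of a relation cannot be cancelled by the later ones. The idea of playing multiplicative relations against an asymptotic formula was used by Schinzel and Wirsing~\cite{SW} for the partition function.

The two steps are combined in Section~\ref{sec:proofs}. Theorem~\ref{thm:poly} is proved in Section~\ref{sec:poly}.

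In what follows, $\nu_p$ is the $p$-adic order, $\pi(y)$ is the number of primes up to $y$, and $\|\cdot\|$ is the $\ell^1$-norm. Implied constants may depend on $f$, $C$, $g$ and $s$.

\section{Small linear relations}\label{sec:box}

\subsection{Main result}
It is convenient to state the first step for integer vectors. In the applications these are vectors of exponents in prime factorisations.

\begin{proposition}\label{prop:box}
Let $B\ge3$ be an integer and $L\ge1$. Suppose that $\bu_1,\ldots,\bu_m\in\Z^t$ satisfy $\|\bu_i\|\le L$, and that
$$
k_1\bu_1+\cdots+k_m\bu_m\ne\mathbf 0
$$
for all integers $k_1,\ldots,k_m$, not all zero, with $|k_i|\le B$. Then the dimension $r$ of their span over $\Q$ satisfies
$$
r\ge m\,\frac{\log B-1}{\log(4BL)} .
$$
\end{proposition}

\subsection{Preparations}
We need a bound for the number of lattice points in an $\ell^1$-ball.

\begin{lemma}\label{lem:ball}
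If $T\ge r\ge1$, then at most $(4eT/r)^r$ vectors $\mathbf w\in\Z^r$ have $\|\mathbf w\|\le T$.
\end{lemma}

\begin{proof}
The number of such vectors with non-negative entries is
$$
\binom{\lfloor T\rfloor+r}{r}\le\frac{(2T)^r}{r!}\le\left(\frac{2eT}{r}\right)^r,
$$
and there are at most $2^r$ choices of signs.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:box}}
We may assume $m\ge1$. No $\bu_i$ vanishes, so $1\le r\le m$. The matrix with rows $\bu_1,\ldots,\bu_m$ has $r$ linearly independent columns. The projection onto the corresponding coordinates is injective on the span of the rows, and does not increase the norm.

By hypothesis, the $(B+1)^m$ vectors
$$
k_1\bu_1+\cdots+k_m\bu_m,\qquad 0\le k_1,\ldots,k_m\le B,
$$
are distinct. Their projections are therefore distinct points of $\Z^r$ of norm at most $BLm$, and Lemma~\ref{lem:ball} gives
$$
B^m\le(4eBLm/r)^r .
$$
Take logarithms and use $1+\log(m/r)\le m/r$. We obtain
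$$
m\log B\le r\log(4BL)+m,
$$
which is the assertion. \qed

\section{The leading exponent of a relation}\label{sec:lead}

\subsection{Main results}
We show that the first non-zero exponent in a relation is much smaller than the largest one. For constant shifts, it also has a large divisor.

\begin{proposition}\label{prop:real}
Let $f$ satisfy~\eqref{eq:n0}, let $n_0\le\ell\le N$, and let $0<\rho\le1/2$ be such that
$$
|f(n+1)|\le\rho\,(n+1)|f(n)|,\qquad \ell\le n<N .
$$
If $k_\ell,\ldots,k_N$ are integers with $|k_n|\le B$ and
\begin{equation}\label{eq:realrel}
\prod_{n=\ell}^N\left(1+\frac{f(n)}{n!}\right)^{k_n}=1,
\end{equation}
then $|k_\ell|\le8B\rho$.
\end{proposition}

\begin{proposition}\label{prop:padic}
Let $a$ be a non-zero integer. Suppose that $\ell\le N$, that $4a^2\mid\ell!$, and that $\ell+1$ is composite. If $k_\ell,\ldots,k_N$ are integers with
\begin{equation}\label{eq:padicrel}
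\prod_{n=\ell}^N\left(1+\frac{n!}{a}\right)^{k_n}=1,
\end{equation}
then $\ell+1$ divides $k_\ell$.
\end{proposition}

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Put $t_n=|f(n)|/n!$. Then $0<t_n<1/2$, and $t_{n+1}\le\rho t_n$ for $\ell\le n<N$. Recall that
$$
|x|/2\le|\log(1+x)|\le2|x|,\qquad |x|\le1/2 .
$$
Taking the logarithm of~\eqref{eq:realrel} and isolating the first term, we find
$$
\frac{|k_\ell|\,t_\ell}{2}\le2B\sum_{\ell<n\le N}t_n\le2Bt_\ell\,\frac{\rho}{1-\rho}\le4B\rho\,t_\ell .
$$
It remains to divide by $t_\ell/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:padic}]
We may assume $k_\ell\ne0$. Put $z_n=n!/a$. Since $4a^2\mid\ell!$, the integer $z_\ell$ is divisible by $4$ and by every prime $q\le\ell$.

Let $q$ be a prime divisor of $\ell+1$. As $\ell+1$ is composite, we have $q\le\ell$. Write $w=\nu_q(z_\ell)$ and $v=\nu_q(\ell+1)$, so that $w\ge1$, and $w\ge2$ if $q=2$.

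For $n>\ell$ we have $(\ell+1)z_\ell\mid z_n$, so $1+z_n$ lies in the multiplicative group $1+q^{w+v}\Z_q$. By~\eqref{eq:padicrel}, so does $(1+z_\ell)^{k_\ell}$. On the other hand, the usual formula for lifting the exponent gives
$$
\nu_q\left((1+z_\ell)^{k_\ell}-1\right)=w+\nu_q(k_\ell).
$$
Hence $\nu_q(k_\ell)\ge v$. This holds for every prime $q\mid\ell+1$, and the result follows.
\end{proof}

\section{Ranks and prime divisors}\label{sec:proofs}

Throughout this section $N$ is large, and
$$
M=N/\log N,\qquad L=3N\log N .
$$
A positive integer $m$ has at most $\log m/\log2$ prime factors, counted with multiplicity. Since $2/\log2<3$, it follows from~\eqref{eq:n0} that
\begin{equation}\label{eq:size}
1+\sum_p\nu_p(n!+f(n))+\sum_p\nu_p(n!)\le L,\qquad n_0\le n\le N .
\end{equation}

\subsection{Arbitrary shifts}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We may assume $\eps<1/2$. Fix $\delta\in(0,1)$ with
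$$
\frac{1-\delta}{2-\delta}>\frac12-\eps,
$$
and put
$$
\rho=N^{\delta-1},\qquad B=\lfloor N^{1-\delta}/9\rfloor .
$$
Then $\rho\le1/2$, $B\ge3$ and $8B\rho<1$. By~\eqref{eq:adm}, for $M<n<N$ we have
$$
\frac{|f(n+1)|}{(n+1)|f(n)|}\le\frac{N^{\delta/2}}{M}\le\rho .
$$

Let $\cB=\cA\cap(M,N]$, so that $|\cB|\ge|\cA|-M$. For $n\in\cB$, let $\bu_n$ be the vector of $p$-adic orders of the positive rational number $1+f(n)/n!$. Here $p$ runs over the finitely many primes that occur in at least one of these numbers. By~\eqref{eq:size}, we have $\|\bu_n\|\le L$.

Suppose that $\sum_{n\in\cB}k_n\bu_n=\mathbf0$, with integers $|k_n|\le B$ not all zero. Put $k_n=0$ for $n\notin\cB$, and let $\ell$ be the least index with $k_\ell\ne0$. Then~\eqref{eq:realrel} holds, and Proposition~\ref{prop:real} gives $|k_\ell|\le8B\rho<1$. This is impossible.

Proposition~\ref{prop:box} therefore applies. As $N\to\infty$,
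$$
\frac{\log B-1}{\log(4BL)}\to\frac{1-\delta}{2-\delta},
$$
so the vectors $\bu_n$ span a space of dimension $r\ge(1/2-\eps)|\cB|$.

Finally, the numbers $1+f(n)/n!$, $n\in\cB$, lie in the group generated by the numbers $n!+f(n)$, $n\in\cA$, and the primes up to $N$. Thus $r\le\rk_f(\cA)+\pi(N)$, and
$$
\rk_f(\cA)\ge\left(\frac12-\eps\right)|\cA|-\frac M2-\pi(N).
$$
The proof is complete, because $\pi(N)\le3M/2$ for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:omega}]
A group of positive rationals composed of $k$ primes has rank at most $k$. Apply Theorem~\ref{thm:rank} to the set of all integers in $[n_0,N]$, with $\eps$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $\cA(N,y)$ be the set of $n\in[n_0,N]$ with $P(n!+f(n))\le y$. Clearly $\rk_f(\cA(N,y))\le\pi(y)$. So Theorem~\ref{thm:rank} shows that, uniformly in $y$,
\begin{equation}\label{eq:smooth}
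|\cA(N,y)|\le(2+o(1))\left(\pi(y)+\frac{2N}{\log N}\right).
\end{equation}
Every $n\in[n_0,N]$ that violates~\eqref{eq:lambda} belongs to $\cA(N,\lambda N\log N)$. By the prime number theorem, $\pi(\lambda N\log N)=(\lambda+o(1))N$. Hence there are at most $(2\lambda+o(1))N$ such $n$. The bound for the upper limit follows on letting $\lambda\to1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost}]
For any fixed $\lambda\in(0,1/2)$, we have $1/\psi(n)<\lambda$ for all large $n$. By Corollary~\ref{cor:density}, the exceptional set in the first assertion has upper density at most $2\lambda$, and so has density zero. The second assertion is~\eqref{eq:smooth} with $y=CN$.
\end{proof}

\subsection{Constant shifts}
For $f=a$ we can use Propositions~\ref{prop:real} and~\ref{prop:padic} together. This excludes relations with exponents up to nearly $N^2$.

\begin{proof}[Proof of Theorem~\ref{thm:const}]
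We may assume $\eps<2/3$. Put
$$
\rho=1/M,\qquad B=\lfloor M^2/8\rfloor .
$$
Let $\cB$ be the set of $n\in\cA$ such that $n>M$ and $n+1$ is composite. Then
$$
|\cB|\ge|\cA|-M-\pi(N+1).
$$
For $n\in\cB$, define a vector in three blocks by
$$
\bu_n=\Bigl(\bigl(\nu_p(n!+a)\bigr)_p,\ \bigl(\nu_p(n!)\bigr)_{p\le N},\ 1\Bigr),
$$
where the first block is indexed by the primes dividing $\prod_{n\in\cB}(n!+a)$. Again $\|\bu_n\|\le L$ by~\eqref{eq:size}.

Suppose that $\sum_{n\in\cB}k_n\bu_n=\mathbf0$, with integers $|k_n|\le B$ not all zero. Put $k_n=0$ for $n\notin\cB$, and let $\ell$ be the least index with $k_\ell\ne0$. The three blocks give
$$
\prod_n(n!+a)^{k_n}=1,\qquad\prod_n(n!)^{k_n}=1,\qquad\sum_nk_n=0 .
$$
Hence both~\eqref{eq:realrel} and~\eqref{eq:padicrel} hold. Proposition~\ref{prop:real} yields
$$
|k_\ell|\le8B\rho\le M<\ell .
$$
Since $\ell>M$ is large, we have $4a^2\mid\ell!$, and Proposition~\ref{prop:padic} yields $\ell+1\mid k_\ell$. These two facts contradict $k_\ell\ne0$.

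We now have $(\log B-1)/\log(4BL)\to2/3$. By Proposition~\ref{prop:box}, the vectors $\bu_n$ span a space of dimension $r\ge(2/3-\eps)|\cB|$. The last two blocks have $\pi(N)+1$ coordinates in total, so $r\le\rk_f(\cA)+\pi(N)+1$. Therefore
\begin{align*}
\rk_f(\cA)&\ge\left(\frac23-\eps\right)|\cA|-\frac23\bigl(M+\pi(N+1)\bigr)-\pi(N)-1\\
&=\left(\frac23-\eps\right)|\cA|-\left(\frac73+o(1)\right)M,
\end{align*}
which proves the first assertion. The second follows as in the proof of Corollary~\ref{cor:density}, with $3/2+o(1)$ in place of the factor $2+o(1)$ in~\eqref{eq:smooth}.
\end{proof}

\section{Polynomial values}\label{sec:poly}

\subsection{Background}
As in~\cite{BO,BPZ}, we compare solutions of~\eqref{eq:poly} with nearby values of $n$. The corresponding $x$ are roots of $g$ modulo $n!$, of size roughly $(n!)^{1/d}$. This is the critical size in the study of small roots of polynomial congruences; see Konyagin and Steger~\cite{KS} and Coppersmith~\cite{Cop}. Lemma~\ref{lem:vdm} below is a standard device from that subject, and by itself just fails to give a bound. The missing gain comes from the prime $2$, which accounts for a proportion of order $1/\log n$ of $\log n!$.

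\subsection{Preparations}
In both lemmas, $g\in\Z[X]$ is monic of degree $d\ge2$.

\begin{lemma}\label{lem:vdm}
Let $K\ge2$, and let $x_1,\ldots,x_K$ be integers such that all $g(x_i)$ are divisible by a positive integer $R$. Then $V=\prod_{i<j}(x_j-x_i)$ is divisible by $R^E$ for some integer $E\ge0$ with
$$
E\ge\binom K2\left(\frac1d-\frac2{K-1}\right).
$$
\end{lemma}

\begin{proof}
For $0\le j<K$, the polynomial
$$
g_j(X)=X^{j-d\lfloor j/d\rfloor}g(X)^{\lfloor j/d\rfloor}
$$
is monic of degree $j$. Hence $\det(g_j(x_i))$ equals the Vandermonde determinant $V$. Its $j$-th column is divisible by $R^{\lfloor j/d\rfloor}$, so we can take
$$
E=\sum_{j=0}^{K-1}\lfloor j/d\rfloor\ge\frac1d\binom K2-K . \qedhere
$$
\end{proof}

We extend $\nu_2$ to an algebraic closure of $\Q_2$.

\begin{lemma}\label{lem:root}
Suppose that $g$ has at least two distinct roots. Then there is a constant $c$, depending only on $g$, such that for every $x\in\Z$ with $g(x)\ne0$, some root $\alpha$ of $g$ satisfies
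$$
\nu_2(x-\alpha)\ge\frac{\nu_2(g(x))}{d-1}-c .
$$
\end{lemma}

\begin{proof}
Let $c$ be the maximum of $\nu_2(\alpha-\beta)$ over pairs of distinct roots. Choose a root $\alpha$ for which $\nu_2(x-\alpha)$ is largest, and let $\mu$ be its multiplicity, so that $1\le\mu\le d-1$. Every other root $\beta$ satisfies $\nu_2(x-\beta)\le\nu_2(\alpha-\beta)\le c$. The roots are integral, so $c\ge0$ and $\nu_2(x-\alpha)\ge0$. Thus
$$
\nu_2(g(x))\le\mu\,\nu_2(x-\alpha)+(d-\mu)c\le(d-1)\bigl(\nu_2(x-\alpha)+c\bigr). \qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}
Let $b$ be the leading coefficient of $g$. Replacing $g(X)$, $x$ and $s$ by $b^{d-1}g(X/b)$, $bx$ and $b^{d-1}s$, we may assume that $g$ is monic.

If $g$ has only one root, then $g=(X-\alpha)^d$ with $\alpha\in\Z$. For large $n$, a prime in $(n/2,n]$ divides $s\cdot n!$ exactly once, so~\eqref{eq:poly} has finitely many solutions. We now assume that $g$ has at least two distinct roots.

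Let $n$ be large, and put
$$
H=\left\lfloor\frac{n}{12d\log n}\right\rfloor,\qquad w=\nu_2(n!),\qquad R=\frac{n!}{2^w}.
$$
Note that $R$ is odd and that $w\log2\ge n/3$. We claim that~\eqref{eq:poly} is solvable for only $O(\log n)$ indices in $[n,n+H]$.

For each such index, choose a solution $x$ and a root $\alpha$ as in Lemma~\ref{lem:root}. There are at most $d$ roots, so it suffices to bound the number $K$ of indices attached to one root. Assume $K\ge2$, and let $x_1,\ldots,x_K$ be the chosen solutions. They are distinct, because the values $g(x_i)$ are distinct. Hence $V=\prod_{i<j}(x_j-x_i)\ne0$.

We have $x_i=O\bigl(((n+H)!)^{1/d}\bigr)$ and
$$
\log (n+H)!\le\log n!+H\log(2n)\le\log n!+\frac n{6d}.
$$
Consequently,
\begin{equation}\label{eq:Vup}
\binom K2^{-1}\log|V|\le\frac{\log R+w\log2}{d}+\frac{n}{6d^2}+O(1).
\end{equation}
On the other hand, $n!$ divides every $g(x_i)$. By Lemma~\ref{lem:root} and the ultrametric inequality, $\nu_2(x_j-x_i)\ge w/(d-1)-c$ for all $i<j$. Combining this with Lemma~\ref{lem:vdm} for the odd number $R$, we get
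\begin{equation}\label{eq:Vlow}
\binom K2^{-1}\log|V|\ge\left(\frac1d-\frac2{K-1}\right)\log R+\frac{w\log2}{d-1}-c\log 2 .
\end{equation}
From~\eqref{eq:Vup} and~\eqref{eq:Vlow} we deduce
$$
\frac{n}{3d^2}\le\frac{w\log2}{d(d-1)}\le\frac{n}{6d^2}+\frac{2\log R}{K-1}+O(1).
$$
Since $\log R\le n\log n$, this gives $K=O(\log n)$, as claimed.

For large $T$, the integers in $[T,2T]$ are covered by $O(\log T)$ intervals of the form $[n,n+H]$ with $T\le n\le 2T$. So they contribute $O((\log T)^2)$ indices. Summing over dyadic ranges completes the proof. \qed

\section{Comments}

Since $\rk_f(\cA)\le|\cA|$, Theorems~\ref{thm:rank} and~\ref{thm:const} are sharp up to the constants $1/2$ and $2/3$ once $|\cA|$ is large compared with $N/\log N$. For the same reason, no estimate for the rank can by itself give more than the size $(1+o(1))n\log n$ that appears in~\eqref{eq:MW}. Our argument also needs many values of $n$ at once. It does not show that $P(n!+f(n))/n\to\infty$ without an exceptional set.

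Some regularity of the shift, such as~\eqref{eq:adm}, is necessary in Theorem~\ref{thm:rank}. Let $m$ be the largest square not exceeding $n$, and take $f(n)=n!/m!$. Then $f(n)\ne0$ and $\log f(n)=O(n^{1/2}\log n)$, so~\eqref{eq:n0} holds for a suitable $n_0$. However,
$$
n!+f(n)=\frac{n!}{m!}\,(m!+1),
$$
and the numbers with $n\le N$ generate a group of rank at most $\pi(N)+N^{1/2}$.

Finally, Theorem~\ref{thm:const} can be read as a statement about congruences. By Wilson's theorem, $n!\equiv-1\pmod p$ always has the solution $n=p-1$. Taking $p=P(n!+1)$ in~\eqref{eq:lambda}, we see that for every $\eps>0$ there are infinitely many primes $p$ for which this congruence has a solution
$$
n\le\left(\frac32+\eps\right)\frac p{\log p}.
$$

\end{document}
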